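\documentclass[a4paper,11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage[british]{babel}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\C}{\mathcal{C}}
\newcommand{\calS}{\mathcal{S}}

\title{The minimum degree threshold for monochromatic cycle partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Kor\'andi, Lang, Letzter and Pokrovskiy proved that minimum degree $n/2+1200r\log n$ forces a large $r$-edge-coloured graph on $n$ vertices to have a partition into $O(r^2)$ monochromatic cycles. We show that $n/2+(2+o(1))\log n/\log\log n$ suffices. The second-order term is optimal up to a factor of $2+o(1)$, for every $r\ge2$.

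At the other end of the range of minimum degrees, we construct $r$-edge-coloured complete graphs that need $\Omega(r\log r)$ monochromatic cycles. This matches the upper bound of Gy\'arf\'as, Ruszink\'o, S\'ark\"ozy and Szemer\'edi, and so determines the order of magnitude in the problem of Erd\H{o}s, Gy\'arf\'as and Pyber for large complete graphs.
\end{abstract}

\section{Introduction}

How many monochromatic cycles are needed to partition the vertices of a graph whose edges are coloured with $r$ colours?\footnote{As usual in this area, the empty set, a single vertex and a single edge count as cycles.} For complete graphs, Erd\H{o}s, Gy\'arf\'as and Pyber~\cite{EGP91} proved the bound $O(r^2\log r)$ and conjectured that the answer is $r$. This is true for $r=2$ by a theorem of Bessy and Thomass\'e~\cite{BT10}, but Pokrovskiy~\cite{Pok14} disproved it for all $r\ge3$. Gy\'arf\'as, Ruszink\'o, S\'ark\"ozy and Szemer\'edi~\cite{GRSS06} showed that $100r\log r$ cycles suffice when the number of vertices is large in terms of $r$. The first superlinear lower bound, $(1-o(1))r\log\log r$, was found recently by Li and Wang~\cite{LW26}, who also obtained the lower bound $\Omega(r\log r)$ for balanced complete bipartite graphs.

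The same question has been studied for large $n$-vertex graphs of high minimum degree. With two colours, minimum degree $3n/4$ guarantees a partition into two cycles~\cite{Let19}. For general $r$, Kor\'andi, Lang, Letzter and Pokrovskiy~\cite{KLLP21} proved that minimum degree $n/2+1200r\log n$ guarantees a partition into $10^7r^2$ cycles, and that the order $r^2$ cannot be improved. They also showed that, with
\[
 \lambda=\lambda(n)=\frac{\log n}{\log\log n},
\]
there are $2$-edge-coloured graphs of minimum degree $n/2+\lambda/16$ that need $\lambda/32$ cycles. This leaves a factor of order $r\log\log n$ between the two bounds on the second-order term of the threshold. More recently, Di Braccio and Patel~\cite{DP26} considered minimum degree $(1-\delta)n$ for fixed $\delta\in(0,1/2)$. They showed that the number of cycles needed is at least of order $r\lceil r/\log(1/\delta)\rceil$, and exceeds this by at most a factor $O(\log r)$.

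We prove that the threshold is $n/2+\Theta(\lambda)$, with constants that do not depend on $r$. We begin with a stronger lower bound.

\begin{prop}\label{prop:lower}
Let $0<\eps<1$ and let $n$ be sufficiently large. Some $2$-edge-coloured graph $G$ on $n$ vertices with $\delta(G)\ge n/2+(1-\eps)\lambda$ has no partition into fewer than $\lambda^{\eps/10}$ monochromatic cycles.
\end{prop}

Our main result matches this up to a factor of two.

\begin{thm}\label{thm:main}
Let $r\ge2$ and $\eps>0$, let $n$ be sufficiently large, and let $G$ be an $r$-edge-coloured graph on $n$ vertices.
\begin{enumerate}[\upshape (a)]
\item If $\delta(G)\ge n/2+(2+\eps)\lambda$, then $G$ has a partition into at most $10^7r^2$ monochromatic cycles.
\item If $\delta(G)\ge n/2$, then $G$ has a partition into at most $(4+\eps)\lambda$ monochromatic cycles.
\end{enumerate}
\end{thm}

By the construction from~\cite{KLLP21} mentioned above, part (b) is also tight up to a constant factor. We do not determine the exact constant in the threshold. The remaining factor of two is the familiar gap between greedy constructions of graphs of large girth and the Moore bound. Lowering the constant $2$ in (a) would rule out certain graphs that the Moore bound allows, as we explain in Section~\ref{sec:degree}.

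Our second result concerns the largest possible minimum degree.

\begin{thm}\label{thm:complete}
Let $r$ be sufficiently large, and let $n$ be sufficiently large in terms of $r$. Some $r$-edge-colouring of $K_n$ has no partition into fewer than $\frac1{500}r\log r$ monochromatic paths or cycles.
\end{thm}

Together with~\cite{GRSS06}, this shows that the answer to the opening question for large complete graphs is $\Theta(r\log r)$. It also shows that the upper bound of Di Braccio and Patel has the right order when $\delta\le e^{-r}$. For intermediate values of $\delta$ a gap of at most $O(\log r)$ remains.

\section{Overview}

The proof of Theorem~\ref{thm:main} uses the framework of~\cite{KLLP21}. Their theorem on robustly $2$-matchable graphs, which we quote, applies unless $G$ is close to a complete bipartite graph. In that case it applies once the two sides have been balanced. The task is therefore to cover exactly $\ell$ vertices of one side by few monochromatic cycles, where $\ell$ is prescribed and each colour may have average degree only about $\ell/r$ inside that side. In~\cite{KLLP21} this is done with the Bondy--Simonovits theorem~\cite{BS74}, which at such degrees only provides cycles of length $\Omega(\log n)$.

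We replace that theorem by a dichotomy valid for all even $\ell\ge(4+\eps)\lambda$. Either there is a monochromatic cycle of length $\ell$ or $\ell+2$, or there is a monochromatic \emph{fan}, that is, a vertex with many neighbours on a short path. The cycle lengths in a fan have Schnirelmann density $\Omega(1/r)$ in the relevant range. By Mann's theorem, few disjoint fans then provide cycles of any required total length.

To prove the dichotomy we show that, if neither outcome holds, the levels of a breadth-first search grow by a factor proportional to the minimum degree in every two steps. The use of such a search goes back to~\cite{BS74}, and was refined by Verstra\"ete~\cite{Ver00} and Pikhurko~\cite{Pik12}. The idea of looking at three consecutive levels is due to Bukh and Jiang~\cite{BJ17}. Their theorem requires degrees exponentially large in $\ell$, whereas ours are linear in $\ell$, so we need a different argument for three levels.

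The two constructions, in Sections~\ref{sec:degree} and~\ref{sec:complete}, can be read independently of the rest.

\section{Preliminaries}

\subsection{Notation}
Logarithms are natural unless a base is shown. The \emph{order} of a graph, path or cycle is its number of vertices. For disjoint sets $X,Y\subseteq V(G)$, we write $G[X,Y]$ for the bipartite graph formed by the edges between them, and $e(X,Y)$ for the number of these edges. Disjoint cycles are always vertex-disjoint, and $V(\C)$ is the set of vertices covered by a family $\C$ of cycles.

\subsection{Robustly matchable graphs}
The following is \cite[Theorem~4.2]{KLLP21} with $\mu=4\cdot10^{-7}$ and $\nu=10^{-5}$, which satisfy the constraints listed there. We have slightly strengthened the hypotheses to simplify them.

\begin{thm}[Kor\'andi--Lang--Letzter--Pokrovskiy]\label{thm:robust}
Let $\nu=10^{-5}$, let $r\ge2$, and let $N$ be sufficiently large. Suppose that an $r$-edge-coloured graph $H$ on $N$ vertices satisfies one of the following.
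\begin{enumerate}[\upshape (1)]
\item $\delta(H)\ge N/2$, and any $\lceil(1/2-\nu)N\rceil$ vertices span at least $\nu N^2$ edges.
\item $H$ is balanced bipartite, $\delta(H)\ge N/32$, and all but at most $N/64$ vertices have degree at least $N/3$.
\end{enumerate}
Then $H$ has a partition into at most $3\cdot10^6r^2$ monochromatic cycles.
\end{thm}

\subsection{Sumsets and transversals}
The \emph{Schnirelmann density} of a set $A$ of non-negative integers is $\inf_{t\ge1}|A\cap\{1,\dots,t\}|/t$. We use two classical theorems in the following forms.

\begin{thm}[Mann~\cite{Man42}]\label{thm:mann}
If each of $A_1,\dots,A_J$ contains $0$ and has Schnirelmann density at least $1/J$, then $A_1+\dots+A_J$ contains every non-negative integer.
\end{thm}

\begin{thm}[Rado~\cite{Rad42}]\label{thm:rado}
Let $(S_p)_{p\in P}$ be a finite family of subsets of a matroid with rank function $\rho$. If $\rho\big(\bigcup_{p\in P'}S_p\big)\ge|P'|$ for all $P'\subseteq P$, then the family has a system of distinct representatives that forms an independent set.
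\end{thm}

\section{Main proof}

We deduce Theorem~\ref{thm:main} from two covering lemmas, which are proved in Section~\ref{sec:covering}. In both, $r\ge2$ and $\eps>0$ are fixed, $n$ is sufficiently large, and $H$ is an $r$-edge-coloured graph on at most $n$ vertices with $\Delta(H)\le n/25$.

\begin{lem}[Exact cover]\label{lem:exact}
Let $\ell\ge(4+\eps)\lambda$ be an integer. If $e(H)\ge\ell n/16$, then $H$ contains at most $10^6r^2$ disjoint monochromatic cycles that together cover exactly $\ell$ vertices.
\end{lem}

\begin{lem}[Rough cover]\label{lem:rough}
Let $\ell\ge(4+\eps)\lambda$ be even, let $\eps\lambda/3\le D\le\ell$, and let $g$ be an integer with $1\le g\le2D$. If $e(H)\ge Dn/5$, then $H$ contains at most $10^4r$ disjoint monochromatic cycles that together cover between $g$ and $g+\ell+1$ vertices.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We treat both parts together, so suppose that $\delta(G)\ge n/2$. By Theorem~\ref{thm:robust}, we may assume that some set $S$ of size $\lceil(1/2-\nu)n\rceil$ spans fewer than $\nu n^2$ edges. Let $T=V(G)\sm S$. Since $e(S,T)\ge|S|n/2-2\nu n^2$, the number of non-edges between $S$ and $T$ is at most
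\[
 |S|(|T|-n/2)+2\nu n^2\le3\nu n^2 .
\]
Hence at most $180\nu n=0.0018n$ vertices have more than $n/30$ non-neighbours in the opposite set, and every other vertex has at least $0.46n$ neighbours there. Simultaneously move all vertices with fewer than $n/4$ neighbours in the opposite set to that set. At most $0.0018n$ vertices move, and we obtain a partition $\{X_0,Y_0\}$ such that
\begin{itemize}
\item $|X_0|$ and $|Y_0|$ differ from $n/2$ by at most $n/500$,
\item every vertex has at least $n/5$ neighbours in the opposite part, and
\item all but at most $n/500$ vertices have at least $0.45n$ neighbours in the opposite part.
\end{itemize}
Call a vertex \emph{flexible} if it has at least $n/25$ neighbours in its own part. Let $Z$ be the set of flexible vertices, and put $X=X_0\sm Z$ and $Y=Y_0\sm Z$. Then $G[X]$ and $G[Y]$ have maximum degree at most $n/25$.

\begin{claim}\label{cla:balance}
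Suppose that, starting from $\{X_0,Y_0\}$, we move at most $n/400$ flexible vertices to the opposite part and delete at most $n/200$ vertices, and that the resulting parts have equal size. Then the remaining vertices have a partition into at most $3\cdot10^6r^2$ monochromatic cycles.
\end{claim}

\begin{proof}
Let $H$ be the bipartite graph between the resulting parts. Every vertex has degree at least $n/25-3n/400\ge n/32$ in $H$. All but at most $n/500+n/400\le|V(H)|/64$ vertices have degree at least $0.45n-3n/400\ge n/3$. So $H$ satisfies condition (2) of Theorem~\ref{thm:robust}.
\end{proof}

If $|X|,|Y|\le n/2$, then any part with more than $n/2$ vertices contains a flexible vertex. We can thus equalise the parts by moving at most $n/500$ flexible vertices and deleting at most one vertex. That vertex becomes a cycle of its own, and Claim~\ref{cla:balance} finishes the proof.

We may therefore assume that $|X|=n/2+k$, where $0<k\le n/500$ and $2k$ is an integer. Move the at most $n/500$ flexible vertices of $X_0$ to the other part. The parts are now $X$ and $Y\cup Z$, and their sizes differ by $2k$. Let $\ell_0$ be the least even integer with $\ell_0\ge(4+\eps)\lambda$.

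Suppose that $2k\ge\ell_0$. As $\delta(G[X])\ge k$, we have $e(G[X])\ge kn/4$. By Lemma~\ref{lem:exact}, at most $10^6r^2$ disjoint monochromatic cycles cover exactly $2k\le n/250$ vertices of $X$. We delete these and apply Claim~\ref{cla:balance}.

From now on $2k<\ell_0$. For part (b), we delete $2k$ vertices of $X$, regard each as a cycle, and apply Claim~\ref{cla:balance}. This gives at most $(4+2\eps)\lambda$ cycles in total, which is enough as $\eps$ is arbitrary.

For part (a), put $d_0=(2+\eps)\lambda$. We first \emph{increase} the imbalance to at least $\ell_0$. Move $z=\min\{|Z|,\lceil\ell_0/2-k\rceil\}$ flexible vertices to the part containing $X$. The imbalance becomes $2k+2z\le\ell_0+1$. If it is at least $\ell_0$, put $y=0$. Otherwise $z=|Z|$, and the smaller part is $Y$, of size $n/2-k-z$. In this case put
\[
 D=d_0-k-z\qquad\text{and}\qquad g=\ell_0-2k-2z .
\]
Then $\delta(G[Y])\ge D$, so $e(G[Y])\ge Dn/5$. Moreover, $\eps\lambda/3\le d_0-\ell_0/2\le D\le\ell_0$ and $1\le g\le2D$. By Lemma~\ref{lem:rough}, at most $10^4r$ disjoint monochromatic cycles cover $y$ vertices of $Y$, for some $y$ with $g\le y\le g+\ell_0+1$. We delete these vertices.

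In either case the imbalance is now $\ell=2k+2z+y$, and $\ell_0\le\ell\le2\ell_0+1\le4d_0$. Since $\delta(G[X])\ge d_0$, we have $e(G[X])\ge d_0n/4\ge\ell n/16$. By Lemma~\ref{lem:exact}, we can delete exactly $\ell$ vertices of $X$ using at most $10^6r^2$ monochromatic cycles. Altogether we have moved at most $n/500+\ell_0$ vertices and deleted $O(\lambda)$, so Claim~\ref{cla:balance} applies. The total number of cycles is at most $4\cdot10^6r^2+10^4r\le10^7r^2$.
\end{proof}

\section{The covering lemmas}\label{sec:covering}

\begin{defn}
A \emph{$(\kappa,L)$-fan} consists of a path of order at most $L$ and a vertex outside it, the \emph{apex}, with at least $\kappa$ neighbours on the path.
\end{defn}

Both covering lemmas rest on the next theorem, which we prove in Section~\ref{sec:even}.

\begin{thm}\label{thm:even}
Let $\ell\ge4$ be even and let $d>250$. Let $G$ be a bipartite graph with $\delta(G)\ge d$ and fewer than $(d/250)^{\lfloor\ell/4\rfloor}$ vertices. Then $G$ contains a cycle of length $\ell$ or $\ell+2$, or a $(d/64,2\ell)$-fan.
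\end{thm}

\begin{cor}\label{cor:even}
Let $\eps,c>0$ and let $n$ be sufficiently large. Let $d\ge c\lambda$ and let $\ell\ge(4+\eps)\lambda$ be even. Every graph with at most $n$ vertices and at least $2dn$ edges contains a cycle of length $\ell$ or $\ell+2$, or a $(d/64,2\ell)$-fan.
\end{cor}

\begin{proof}
The graph has a bipartite subgraph with at least $dn$ edges, and hence one of minimum degree at least $d$. Also $\lfloor\ell/4\rfloor\log(d/250)\ge(1+\eps/4-o(1))\log n>\log n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rough}]
After deleting fewer than $2D$ vertices from $H$, at least $Dn/5-2Dn/25\ge Dn/10$ edges remain. Apply Corollary~\ref{cor:even} to the most frequent colour, with $d=D/(20r)$. We get a monochromatic cycle of length $\ell$ or $\ell+2$, or a monochromatic $(D/(1280r),2\ell)$-fan. In the latter case the apex has at least $D/(2560r)$ neighbours on some subpath of order at most $\ell$. So in either case there is a monochromatic cycle of order between $D/(2560r)$ and $\ell+2$. Remove such cycles one at a time until at least $g$ vertices are covered. This takes at most $5120r+1$ cycles, and they cover at most $g+\ell+1$ vertices.
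\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exact}]
The bounds on $e(H)$ and $\Delta(H)$ imply that $H$ has at least $\ell$ vertices. Let $\ell'\in\{\ell-3,\ell-2\}$ be even. If there is a monochromatic cycle of length $\ell'$ or $\ell'+2$, we add at most three single vertices and are done. Assume there is none, and put $J=40960r$.

\begin{claim}\label{cla:density}
Let $W\subseteq V(H)$ with $|W|\le5\ell/4$, and let $1\le R\le\ell$ be an integer. There is a set $U\subseteq V(H)\sm W$ of at most $R$ vertices such that, for each $t\in\{1,\dots,R\}$, at least $t/J$ of the numbers $1,\dots,t$ are orders of monochromatic cycles in $H[U]$.
\end{claim}

\begin{proof}
The graph $H-W$ has at least $\ell n/16-\ell n/20=\ell n/80$ edges. Apply Corollary~\ref{cor:even} to its most frequent colour, with $\ell'$, $\eps/2$ and $d=\ell/(160r)$. We obtain a monochromatic $(4\ell/J,2\ell)$-fan, with apex $p$ and path $v_1\dots v_s$. For the rest of this proof, neighbours are taken in the fan.

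Let $f(j)$ be the number of neighbours of $p$ among $v_1,\dots,v_j$, minus $j/J$. Then $f(0)=0$ and $f(s)\ge2\ell/J$. Choose $j_0$ minimising $f$, discard $v_1,\dots,v_{j_0}$, and renumber the rest of the path from~$1$. Now $p$ has at least $j/J$ neighbours in every initial segment of order $j$, and at least $2\ell/J$ neighbours in total. So for every $j\le\ell$ it has at least $j/J$ neighbours $v_i$ with $i\le j$. In particular, $v_1$ is a neighbour of $p$.

Each neighbour $v_i$ gives a cycle $pv_1\dots v_i$ of order $i+1$, and $p$ alone is a cycle of order $1$. This yields at least $1+(t-1)/J\ge t/J$ different orders up to $t$. Take $U=\{p\}\cup\{v_i:i<R\}$.
\end{proof}

We choose cycles one at a time, and write $R$ for the number of vertices still to be covered, starting from $R=\ell$. While $R>\ell/(4J)$, apply Claim~\ref{cla:density} with $W$ the set of covered vertices and $t=R$. It provides a further monochromatic cycle of order between $R/J$ and $R$. Each step multiplies $R$ by at most $1-1/J$, so after at most $J\log(4J)+1$ steps we have $R\le\ell/(4J)$.

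If $R=0$ we are done. Otherwise, use Claim~\ref{cla:density} repeatedly to find $J$ sets $U_1,\dots,U_J$, disjoint from each other and from the cycles chosen so far. This is possible as $\ell+JR\le5\ell/4$. Let $A_i$ consist of $0$, the orders of the monochromatic cycles in $H[U_i]$, and all integers greater than $R$. Each $A_i$ has Schnirelmann density at least $1/J$. By Theorem~\ref{thm:mann}, we can write $R=a_1+\dots+a_J$ with $a_i\in A_i$. Since $a_i\le R$, there is a monochromatic cycle of order $a_i$ in $H[U_i]$. Adding these, we cover exactly $\ell$ vertices with at most $J\log(4J)+J+1\le10^6r^2$ cycles.
\end{proof}

\section{Even cycles and fans}\label{sec:even}

This section contains the proof of Theorem~\ref{thm:even}. The first lemma is a variant of the usual way of closing a path through a search tree~\cite{BS74,Ver00}. Since two cycle lengths are allowed, a long path is all that it needs.

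\begin{lem}\label{lem:tree}
Let $\ell\ge4$ be even. Let $T$ be a rooted tree in a graph $G$, let $X$ be a set of vertices of $T$ at a common depth $i<\ell/2$, and let $W\subseteq V(G)\sm V(T)$. If $G[X,W]$ contains a path of order $2\ell$, then $G$ contains a cycle of length $\ell$ or $\ell+2$.
\end{lem}

\begin{proof}
Let $x_1,\dots,x_\ell$ be the vertices of the path that lie in $X$, in order. Let $w$ be their deepest common ancestor, say at depth $i-h$, and let $c_a$ be the child of $w$ on the path in $T$ from $w$ to $x_a$. The $c_a$ are not all equal. If $a<b$ and $c_a\ne c_b$, then the path and the tree together contain a cycle of length $2(b-a)+2h$.

Put $t=\ell/2-h$, so that $1\le t<\ell/2$. If there is no cycle of length $\ell$ or $\ell+2$, then the sequence $(c_a)$ has periods $t$ and $t+1$. Hence $c_a=c_{a+t+1}=c_{a+1}$ for all $a\le t$. Having period $t$, the sequence is then constant, a contradiction.
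\end{proof}

For $\kappa>0$, call a graph \emph{$\kappa$-thin} if every vertex has fewer than $\kappa$ neighbours on every path that avoids it. Subgraphs of $\kappa$-thin graphs are $\kappa$-thin, and an end of a longest path has degree less than $\kappa$. It follows that
\begin{equation}\label{eq:thin}
 e(F)\le\kappa|V(F)|\qquad\text{for every $\kappa$-thin graph $F$.}
\end{equation}

\begin{lem}\label{lem:connectors}
Let $\C$ be a family of disjoint cycles in a $\kappa$-thin graph. Then at most $2|\C|$ vertices outside $V(\C)$ have at least $2\kappa$ neighbours in $V(\C)$.
\end{lem}

\begin{proof}
Let $P$ be the set of these vertices, and suppose that $|P|>2|\C|$. Consider the matroid on $V(\C)$ in which a set is independent if it has at most two vertices on each cycle. Its rank function is $\rho(S)=\sum_{C\in\C}\min\{2,|S\cap V(C)|\}$. For $P'\subseteq P$, let $\Gamma(P')$ be the set of vertices of $V(\C)$ with a neighbour in $P'$.

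We have $\rho(\Gamma(P))<|P|$. Choose a minimal $P'\subseteq P$ with $\rho(\Gamma(P'))<|P'|$, and put $S=\Gamma(P')$. Both $P'$ and $S$ are non-empty. By minimality and Theorem~\ref{thm:rado}, all but one of the vertices of $P'$ can be matched onto a set $B\subseteq S$ that is independent in the matroid. As $|B|=|P'|-1\ge\rho(S)$, the set $B$ has exactly $\min\{2,|S\cap V(C)|\}$ vertices on each $C\in\C$. Write $p(b)$ for the vertex matched to $b\in B$.

Start with any $a_1\in S$. Given $a_j\in S$, let $C_j$ be the cycle containing it. Choose $b_j\in B\cap V(C_j)$, with $b_j\ne a_j$ unless $a_j$ is the only vertex of $S$ on $C_j$. If $p(b_j)$ has a neighbour on a cycle of $\C$ other than $C_1,\dots,C_j$, let $a_{j+1}\in S$ be such a neighbour. Otherwise stop, and put $s=j$.

Each $C_j$ contains two $a_j$-$b_j$-paths, possibly equal, which together cover $S\cap V(C_j)$. Join these up using the paths $b_j\,p(b_j)\,a_{j+1}$ for $j<s$. We obtain two paths that avoid $p(b_s)$ and together contain all its neighbours in $V(\C)$. One of them contains at least $\kappa$ of these neighbours, which is impossible in a $\kappa$-thin graph.
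\end{proof}

The next lemma is our tool for three consecutive levels. Its proof adapts P\'osa's argument~\cite{Pos63} for covering a graph $G$ by $\alpha(G)$ disjoint cycles.

\begin{lem}\label{lem:three}
Let $F$ be a $\kappa$-thin bipartite graph with parts $X$ and $P\cup Q$, where $P\cap Q=\emptyset$. Suppose that every vertex of $P$ has degree at least $2\kappa$, and that every vertex of $X$ has at least $d'>3\kappa$ neighbours in $Q$. Then $|P|\le6|Q|/(d'-3\kappa)$.
\end{lem}

\begin{proof}
We build a family $\C$ of disjoint cycles in $F[X,Q]$, starting from the empty family. At each stage, call a vertex of $X\sm V(\C)$ \emph{active} if it has fewer than $2\kappa$ neighbours in $V(\C)$. A vertex that ceases to be active never becomes active again.

While there is an active vertex, take a longest path $x_1q_1x_2\dots q_{s-1}x_s$ with all $x_i$ active and all $q_i\in Q\sm V(\C)$. Let $R$ be the set of neighbours of $x_s$ in $Q\sm V(\C)$ that are not on this path. As $x_s$ is active and $F$ is $\kappa$-thin, $|R|\ge d'-3\kappa$. By the choice of the path, every active vertex with a neighbour in $R$ is one of the $x_i$. Let $j$ be least such that $x_j$ has a neighbour $q\in R$, and add the cycle $x_jq_j\dots x_sq$ to $\C$. (It is an edge if $j=s$.)

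After this step no vertex of $R$ has an active neighbour. So the sets $R$ from different steps are disjoint, and the process ends with $|\C|\le|Q|/(d'-3\kappa)$. No vertex is active at that point, so by Lemma~\ref{lem:connectors} at most $2|\C|$ vertices of $X$ are uncovered. Adding these as single vertices, we cover $X$ by at most $3|Q|/(d'-3\kappa)$ disjoint cycles avoiding $P$. A second application of Lemma~\ref{lem:connectors} gives the bound on $|P|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Put $\kappa=d/64$, and suppose that $G$ contains no cycle of length $\ell$ or $\ell+2$ and no $(\kappa,2\ell)$-fan. Fix a vertex and let $V_i$ be the set of vertices at distance $i$ from it. Since $G$ is bipartite, every edge meeting these levels joins two consecutive ones.

\begin{claim}\label{cla:thin}
Let $1\le i<\ell/2$, let $A'\subseteq V_{i-1}$, and let $X\subseteq V_i$ be a set of vertices that each have a neighbour in $A'$. Then $G[X,(V_{i-1}\sm A')\cup V_{i+1}]$ is $\kappa$-thin.
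\end{claim}

\begin{proof}
Give each vertex of $X$ a parent in $A'$, and continue upwards through the levels to obtain a rooted tree. By Lemma~\ref{lem:tree}, the graph in question has no path of order $2\ell$. As it contains no $(\kappa,2\ell)$-fan, it is $\kappa$-thin.
\end{proof}

In particular, $G[V_i,V_{i+1}]$ is $\kappa$-thin for $0\le i<\ell/2$; for $i=0$ it is a star and this is clear. Let $B_i$ be the set of vertices of $V_i$ with fewer than $d/2=32\kappa$ neighbours in $V_{i+1}$, so that $B_0=\emptyset$. We claim that, for $0\le i<\ell/2$,
\begin{equation}\label{eq:levels}
 |B_{i+1}|\le|V_i|/31\qquad\text{and}\qquad|V_{i+1}|\ge|V_i| .
\end{equation}
The first inequality holds because $32\kappa|B_{i+1}|\le e(V_i,B_{i+1})\le\kappa(|V_i|+|B_{i+1}|)$ by~\eqref{eq:thin}. For the second, induction gives $|B_i|\le|V_i|/31$, and hence $30\kappa|V_i|\le e(V_i,V_{i+1})\le\kappa(|V_i|+|V_{i+1}|)$.

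It remains to show that
\begin{equation}\label{eq:growth}
 |V_{i+2}|\ge\frac d{250}|V_i|\qquad\text{for }0\le i\le\ell/2-2 ,
\end{equation}
since this implies that $G$ has at least $(d/250)^{\lfloor\ell/4\rfloor}$ vertices.

Suppose that~\eqref{eq:growth} fails for some $i$. Then $|V_{i+1}|\le|V_{i+2}|\le\kappa|V_i|$. At each vertex of $V_i\sm B_i$, mark exactly $\lceil d/2\rceil$ edges to $V_{i+1}$. At least $30\kappa|V_i|$ edges are marked. By~\eqref{eq:thin} and~\eqref{eq:levels}, at most $2\kappa|V_i|$ of them end in $B_{i+1}$. At most $|V_{i+1}|\le\kappa|V_i|$ of them end at a vertex with only one neighbour in $V_i$. This leaves at least $27\kappa|V_i|$ marked edges.

Split $V_i$ uniformly at random into two sets $A$ and $A'$, and let $X$ be the set of vertices of $V_{i+1}\sm B_{i+1}$ with a neighbour in $A'$. Each of the remaining marked edges joins $A$ to $X$ with probability at least $1/4$. Fix a split for which at least $6\kappa|V_i|$ marked edges do so. Let $P$ be the set of vertices of $A$ with at least $2\kappa$ neighbours in $X$. Then $\lceil d/2\rceil|P|+2\kappa|V_i|\ge6\kappa|V_i|$, so $|P|\ge|V_i|/16$.

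By Claim~\ref{cla:thin}, the graph $G[X,P\cup V_{i+2}]$ is $\kappa$-thin. Lemma~\ref{lem:three} with $Q=V_{i+2}$ and $d'=32\kappa$ gives
\[
 \frac{|V_i|}{16}\le|P|\le\frac{6|V_{i+2}|}{29\kappa}\le\frac{14|V_{i+2}|}{d}.
\]
Thus~\eqref{eq:growth} holds for this $i$ after all.
\end{proof}

\section{Sharpness for the minimum degree}\label{sec:degree}

As in~\cite{KLLP21}, we place a blue graph inside the larger part of a red complete bipartite graph. There the blue graph has large girth. We do better by allowing short cycles, provided that they are very short. To this end we blow up one side of a bipartite graph of large girth, a device used by Lazebnik, Ustimenko and Woldar~\cite{LUW94} for the even cycle problem.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $D$ be the least integer with $D\ge2(1-\eps)\lambda$ and $D\equiv n\pmod2$. Put
\[
 N=\frac{n+D}2,\qquad a=\lceil\lambda^{\eps/8}\rceil,\qquad t=\lceil D/a\rceil,\qquad g=\lceil(1-\eps/2)\lambda\rceil .
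\]
Take disjoint sets $U$ and $V$ with $|U|=\lfloor N/(D+t)\rfloor$ and $|V|=N-t|U|$. Then $D|U|\le|V|\le2D|U|$.

\begin{claim}\label{cla:girth}
There is a bipartite graph $F$ with parts $U$ and $V$ and girth greater than $2g$, in which the vertices of $V$ have degree $a$ and those of $U$ have degree at least $D$.
\end{claim}

\begin{proof}
We argue greedily, in the spirit of Erd\H{o}s and Sachs~\cite{ES63}, adding the vertices of $V$ one at a time. For $D|U|$ of them we prescribe the first neighbour, so that each vertex of $U$ is prescribed $D$ times. Every other neighbour of a new vertex $v$ is chosen to have current degree at most $4aD$, and to be at distance more than $2g$, in the graph built before $v$, from the neighbours of $v$ already chosen. This creates no cycle of length at most $2g$, and keeps all degrees in $U$ at most $6aD$.

There are never more than $2aD|U|$ edges, so at least half of the vertices of $U$ satisfy the degree requirement. The distance requirement excludes at most $2a(6a^2D)^g\le n^{1-\eps/4+o(1)}$ vertices of $U$. As $|U|=n^{1-o(1)}$, a choice is always available.
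\end{proof}

Replace each vertex of $U$ by a class of $t$ twins. The resulting graph $F'$ has $N$ vertices and minimum degree at least $D$. We claim that every cycle of $F'$ has order at most $2t$ or more than $2g$. Indeed, let $C$ be a cycle with $4\le|V(C)|\le2g$. Its projection to $F$ is a tree. If the two neighbours on $C$ of some $v\in V$ were in different classes, then $v$ and the projection of $C-v$ would give a cycle in this tree. So $C$ meets only one class, and has order at most $2t$.

Let $G$ consist of a blue copy of $F'$ on a set $X$, an independent set $Y$ of size $(n-D)/2$, and all edges between $X$ and $Y$ in red. Then $\delta(G)\ge(n+D)/2\ge n/2+(1-\eps)\lambda$.

Suppose that $G$ has a partition into $f<a/4$ monochromatic cycles. A cycle that meets both $X$ and $Y$ has equally many vertices in each, and a non-empty cycle inside $Y$ is a single vertex. So the cycles inside $X$ cover between $D$ and $D+f$ vertices in total. Since $D+f\le2g$, each of them has order at most $2t\le4D/a$. Together they cover at most $4Df/a<D$ vertices, a contradiction. Hence at least $a/4\ge\lambda^{\eps/10}$ cycles are needed.
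\end{proof}

\begin{rem*}
Only the girth in Claim~\ref{cla:girth} limits this construction. The Moore bound says that a graph as in the claim has at least $(D-1)^{\lfloor g/2\rfloor}$ vertices. For $D=\Theta(\lambda)$ this allows $g$ to be as large as $(2-o(1))\lambda$. If such graphs exist with $g=(2-o(1))\lambda$, $D=(4-o(1))\lambda$ and $a$ tending slowly to infinity, then the same proof shows that the constant $2$ in Theorem~\ref{thm:main}(a) is best possible. We do not know whether they exist.
\end{rem*}

\section{Sharpness for complete graphs}\label{sec:complete}

In the construction of Li and Wang~\cite{LW26}, the vertices are split into ordered blocks, and each vertex assigns distinct random colours to the earlier blocks. This makes a vertex hard to cover by edges going backwards. We build on that idea with a second round of random choices, made by the earlier end of each edge. As a result, a vertex is also hard to cover by edges going forwards.

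\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Every cycle has a spanning path, so it is enough to consider paths. Let $m$ be the largest power of $2$ with $17m^2+1\le r$, and put $K=\frac15\log_2m$. Since $m^2\ge r/68$, we have $Km^2\ge\frac1{500}r\log r$ for large $r$. We construct a colouring with no partition into at most $Km^2$ monochromatic paths. Terms $o(1)$ refer to $n\to\infty$ with $r$ fixed.

\medskip\noindent\textbf{The colouring.}
Let $\Omega$ be a vector space over $\mathbb F_2$ with $8m$ elements. Take distinct non-zero linear forms $f_1,\dots,f_m$ on $\Omega$, and let $P_j=f_j^{-1}(1)$. Then $|P_j\sm P_h|=2m$ whenever $j\ne h$. Split the vertices into blocks $B_1,\dots,B_m$ as evenly as possible. Each vertex $v\in B_h$ independently receives a random \emph{label}, made up of three independent parts.
\begin{enumerate}[\upshape (L1)]
\item For $j=1,\dots,h-1$ in turn, choose $x_j(v)$ uniformly among the elements of $P_j\sm P_h$ other than $x_1(v),\dots,x_{j-1}(v)$, and independently choose $y_j(v)\in[m]$ uniformly.
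\item For each $x\in P_h$, independently choose a uniformly random injection $\phi_{v,x}:[m]\to[2m]$.
\item Choose a uniformly random point $z(v)$ of an affine plane of order $m^2$.
\end{enumerate}
Given the earlier choices, the pair $(x_j(v),y_j(v))$ takes any particular value with probability at most $1/m^2$. Similarly, given the other values of the injections, $\phi_{v,x}(y)$ takes any particular value with probability at most $1/m$.

The number of possible labels depends only on $r$. By the law of large numbers, we may fix the labels so that, in every block, every label occurs $1+o(1)$ times as often as expected.

An edge $uv$ inside a block is coloured by the direction of a line through $z(u)$ and $z(v)$. This uses $m^2+1$ colours, which are not used elsewhere. A path in one of these colours stays within one block and one line, so it has at most $(1+o(1))n/m^3$ vertices.

Now let $u\in B_j$ and $v\in B_h$ with $j<h$. Put
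\[
 x=x_j(v),\qquad y=y_j(v),\qquad k=\phi_{u,x}(y).
\]
We give $uv$ the colour $(x,k)\in\Omega\times[2m]$, and call $(j,x,y,k)$ its \emph{type}. In total we have used at most $17m^2+1\le r$ colours.

\begin{claim}\label{cla:type}
All edges of colour $(x,k)$ at a given vertex have the same type.
\end{claim}

\begin{proof}
Let $w\in B_h$, and consider an edge of type $(j,x,y,k)$ at $w$. If $x\in P_h$, then $w$ is its earlier end. So $j=h$, and $y$ is determined by $\phi_{w,x}(y)=k$. If $x\notin P_h$, then $w$ is its later end. So $j$ is determined by $x_j(w)=x$, and $y=y_j(w)$.
\end{proof}

\noindent\textbf{Counting paths.}
Suppose that there is a partition into at most $Km^2$ monochromatic paths. Let $\calS$ be the set of types of their edges. By Claim~\ref{cla:type}, each path contributes at most one type, so $|\calS|\le Km^2$. Let $s_j$ and $s_{j,x,y}$ be the numbers of types in $\calS$ that begin with $j$ and with $(j,x,y)$, respectively. Call an index $j$ \emph{heavy} if $s_j>m^2/2$, and a triple $(j,x,y)$ \emph{heavy} if $s_{j,x,y}>m/2$. There are at most $2K$ heavy indices and at most $2Km$ heavy triples.

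Let $Z$ consist of the vertices in blocks with a heavy index, the vertices $v$ for which $(j,x_j(v),y_j(v))$ is heavy for some $j$, and the vertices of those paths that use an edge inside a block. Then
\[
 |Z|\le(1+o(1))\Big(2K\cdot\frac nm+2Km\cdot\frac n{m^2}+Km^2\cdot\frac n{m^3}\Big)=(1+o(1))\frac{5Kn}m .
\]
Let $I$ be the set of vertices $v$, say $v\in B_h$, such that
\begin{enumerate}[\upshape (i)]
\item for each non-heavy $j<h$, no type in $\calS$ begins with $(j,x_j(v),y_j(v))$, and
\item for each non-heavy triple $(h,x,y)\in\{h\}\times P_h\times[m]$, we have $(h,x,y,\phi_{v,x}(y))\notin\calS$.
\end{enumerate}

If $v\in I$ and $vw$ is an edge of one of the paths, then $w\in Z$. This is clear if $w$ is in the same block as $v$. If $w$ is in an earlier block, then that block has a heavy index by (i). If $w$ is in a later block, then $(h,x_h(w),y_h(w))$ is heavy by (ii). So, after orienting the paths, every vertex of $I$ is either last on its path or followed by a vertex of $Z$. Hence
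\begin{equation}\label{eq:IZ}
 |I|\le|Z|+Km^2 .
\end{equation}

To bound $|I|$ from below, consider a random label for the block $B_h$, and reveal its entries one at a time. We use that $1-\xi\ge4^{-\xi}$ for $0\le\xi\le1/2$. Condition (i) holds with probability at least
\[
 \prod_{j<h\text{ not heavy}}\Big(1-\frac{s_j}{m^2}\Big)\ge4^{-K},
\]
and, independently, condition (ii) holds with probability at least
\[
 \prod_{(h,x,y)\text{ not heavy}}\Big(1-\frac{s_{h,x,y}}{m}\Big)\ge4^{-s_h/m}.
\]
The average of $s_h/m$ over $h\in[m]$ is at most $K$. By convexity,
\[
 |I|\ge(1-o(1))\frac nm\sum_{h=1}^m4^{-K}4^{-s_h/m}\ge(1-o(1))16^{-K}n .
\]
Comparing with~\eqref{eq:IZ} gives $16^{-K}\le(1+o(1))5K/m$, that is, $m^{1/5}\le(1+o(1))\log_2m$. This is false when $r$ is large.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT10} S.~Bessy and S.~Thomass\'e, \emph{Partitioning a graph into a cycle and an anticycle, a proof of Lehel's conjecture}, J. Combin. Theory Ser. B \textbf{100} (2010), 176--180.

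\bibitem{BS74} J.~A.~Bondy and M.~Simonovits, \emph{Cycles of even length in graphs}, J. Combin. Theory Ser. B \textbf{16} (1974), 97--105.

\bibitem{BJ17} B.~Bukh and Z.~Jiang, \emph{A bound on the number of edges in graphs without an even cycle}, Combin. Probab. Comput. \textbf{26} (2017), 1--15; corrected version at arXiv:1403.1601.

\bibitem{DP26} F.~Di Braccio and V.~Patel, \emph{Monochromatic cycle partitions of $r$-edge-coloured graphs with high minimum degree}, arXiv:2601.22117 (2026).

\bibitem{EGP91} P.~Erd\H{o}s, A.~Gy\'arf\'as and L.~Pyber, \emph{Vertex coverings by monochromatic cycles and trees}, J. Combin. Theory Ser. B \textbf{51} (1991), 90--95.

\bibitem{ES63} P.~Erd\H{o}s and H.~Sachs, \emph{Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe \textbf{12} (1963), 251--257.

\bibitem{GRSS06} A.~Gy\'arf\'as, M.~Ruszink\'o, G.~N.~S\'ark\"ozy and E.~Szemer\'edi, \emph{An improved bound for the monochromatic cycle partition number}, J. Combin. Theory Ser. B \textbf{96} (2006), 855--873.

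\bibitem{KLLP21} D.~Kor\'andi, R.~Lang, S.~Letzter and A.~Pokrovskiy, \emph{Minimum degree conditions for monochromatic cycle partitioning}, J. Combin. Theory Ser. B \textbf{146} (2021), 96--123; arXiv:1902.05882.

\bibitem{LUW94} F.~Lazebnik, V.~A.~Ustimenko and A.~J.~Woldar, \emph{Properties of certain families of $2k$-cycle-free graphs}, J. Combin. Theory Ser. B \textbf{60} (1994), 293--298.

\bibitem{Let19} S.~Letzter, \emph{Monochromatic cycle partitions of $2$-coloured graphs with minimum degree $3n/4$}, Electron. J. Combin. \textbf{26} (2019), P1.19.

\bibitem{LW26} H.~Li and L.~Wang, \emph{Superlinear lower bounds for monochromatic path partitions}, arXiv:2608.09895 (2026).

\bibitem{Man42} H.~B.~Mann, \emph{A proof of the fundamental theorem on the density of sums of sets of positive integers}, Ann. of Math. \textbf{43} (1942), 523--527.

\bibitem{Pik12} O.~Pikhurko, \emph{A note on the Tur\'an function of even cycles}, Proc. Amer. Math. Soc. \textbf{140} (2012), 3687--3692.

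\bibitem{Pok14} A.~Pokrovskiy, \emph{Partitioning edge-coloured complete graphs into monochromatic cycles and paths}, J. Combin. Theory Ser. B \textbf{106} (2014), 70--97.

\bibitem{Pos63} L.~P\'osa, \emph{On the circuits of finite graphs}, Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl. \textbf{8} (1963), 355--361.

\bibitem{Rad42} R.~Rado, \emph{A theorem on independence relations}, Quart. J. Math. Oxford Ser. \textbf{13} (1942), 83--89.

\bibitem{Ver00} J.~Verstra\"ete, \emph{On arithmetic progressions of cycle lengths in graphs}, Combin. Probab. Comput. \textbf{9} (2000), 369--373.

\end{thebibliography}

\end{document}
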